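\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[An adjunction obstruction to Lagrangian isotopy]{An adjunction obstruction to Lagrangian isotopy of surfaces of positive genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a symplectomorphism of a $K3$ surface acting trivially on cohomology. We show that if a Lagrangian surface of positive genus is isotopic to its image under $f$ through Lagrangian surfaces, with no condition on the flux, then it satisfies an adjunction inequality for the Seiberg-Witten invariants of $f$. As a consequence, for every $g \ge 1$ there are infinitely many Lagrangian surfaces of genus $g$ which are smoothly isotopic, but of which no two are Lagrangian isotopic. In a projective $K3$ surface, every homologically essential Lagrangian surface of positive genus belongs to such a family. In genus one the members of the family cannot even be made disjoint by Lagrangian isotopies.
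\end{abstract}

\maketitle

\section{Introduction}

The Lagrangian knot problem \cite{ep} asks when two Lagrangian surfaces in a symplectic $4$-manifold are smoothly isotopic, and when they are {\em Lagrangian isotopic}, that is, joined by a path of embedded Lagrangian surfaces. For spheres the two relations differ, by a theorem of Seidel \cite{sei1,sei2}: {\em there are symplectic $4$-manifolds, including $K3$ surfaces, which contain infinitely many smoothly isotopic Lagrangian spheres of which no two are Lagrangian isotopic.} His proof uses Floer homology, which applies because a Lagrangian isotopy of spheres is automatically Hamiltonian.

In positive genus a Lagrangian isotopy may have non-zero flux. It then need not come from any ambient symplectic isotopy, and Floer homology need not be preserved. The exotic tori of Chekanov and Vianna \cite{che,via} illustrate the difference. They are distinct up to Hamiltonian isotopy, yet any two Lagrangian tori in $\mathbb{R}^4$, $\mathbb{CP}^2$ or monotone $S^2 \times S^2$ are Lagrangian isotopic \cite{dgi}. The homologous Lagrangian tori of Vidussi and Fintushel--Stern \cite{vid,fs} are not Lagrangian isotopic, but neither are they smoothly isotopic.

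In this paper we show that smooth and Lagrangian isotopy differ in every positive genus. The method comes from Baraglia \cite{bar}. He observed that a surface which is isotopic to its image under a diffeomorphism sweeps out a family of surfaces in the mapping torus. Stretching the metric around this family shows that the surface satisfies an adjunction inequality for the Seiberg-Witten invariants of the diffeomorphism. A surface violating the inequality therefore has infinitely many non-isotopic iterates. Our maps will be smoothly isotopic to the identity, so we need an invariant which depends on the symplectic form, and a way of stretching which is adapted to it.

By a {\em symplectic $K3$ surface} $(X,\omega)$ we mean the smooth $4$-manifold underlying a $K3$ surface, together with a symplectic form satisfying $c_1(\omega)=0$, for example a K\"ahler form. Surfaces in $X$ are closed, connected, oriented and embedded. We identify $H_2(X)$ with $H^2(X)$ and put
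\[
\Delta_\omega = \{ \delta \in H^2(X;\mathbb{Z}) \mid \delta^2 = -2, \ \delta \cdot [\omega] = 0 \}.
\]
Let $f$ be a symplectomorphism acting trivially on $H^2(X;\mathbb{Z})$. For $\delta \in \Delta_\omega$ we define in Section \ref{sec:sw} an integer $q_\delta(f)$. Up to a wall-crossing correction, it counts solutions of the Seiberg-Witten equations on the fibres of the mapping torus of $f$, for the spin$^c$-structure with first Chern class $2\delta$, as the perturbation moves from a large negative to a large positive multiple of $\omega$.

\begin{definition}
A class $c \in H^2(X;\mathbb{Z})$ is {\em $(f,\omega)$-basic} if $c = 2\delta$ for some $\delta \in \Delta_\omega$ with $q_\delta(f) \neq 0$.
\end{definition}

\begin{theorem}\label{thm:adj}
Let $(X,\omega)$ be a symplectic $K3$ surface, $f$ a symplectomorphism acting trivially on $H^2(X;\mathbb{Z})$ and $L \subset X$ a Lagrangian surface of genus $g \ge 1$. Suppose that $f(L)$ is Lagrangian isotopic either to $L$ or to a surface disjoint from $L$. Then every $(f,\omega)$-basic class $c$ satisfies
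\[
2g-2 \ge [L]^2 + | c \cdot [L] |.
\]
Since $[L]^2 = 2g-2$, this means that $c \cdot [L] = 0$.
\end{theorem}

The invariant $q_\delta$ is an integer-valued variant of the mod $2$ invariant which Smirnov \cite{smi}, building on Kronheimer \cite{kro}, used to prove that many $K3$ surfaces have infinitely generated symplectic mapping class group. The proof of Theorem \ref{thm:adj} also uses Gompf's observation that an essential Lagrangian surface becomes symplectic after a small change of the form \cite{gom}, the inflation of Lalonde and McDuff \cite{lm}, and an estimate of Taubes \cite{tau}. We apply this estimate on only a part of $X$, in the spirit of \cite{km}. The main new point is that a Lagrangian surface can be made symplectic, with the same orientation, for perturbations of both $\omega$ and $-\omega$. Once its neighbourhood has been stretched, the equations have no solutions regardless of what is done on the rest of $X$, and so we can pass from $-\omega$ to $\omega$.

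A Lagrangian sphere $S$ determines a Dehn twist $\tau_S$, whose square is smoothly isotopic to the identity. We will see that $2[S]$ is always $(\tau_S^2,\omega)$-basic. This leads to the following.

\begin{theorem}\label{thm:twist}
Let $L$ be a Lagrangian surface of positive genus in a symplectic $K3$ surface. Let $S_1, \dots, S_k$ be Lagrangian spheres with $[S_i] \cdot [L] \neq 0$ for all $i$ and $[S_i] \neq \pm [S_j]$ for $i \neq j$. For $n \in \mathbb{Z}^k$ put
\[
L_n = \tau_{S_1}^{2n_1} \cdots \tau_{S_k}^{2n_k}(L).
\]
\begin{itemize}
\item[(1)] The surfaces $L_n$ are all smoothly isotopic.
\item[(2)] If $n \neq m$, then $L_n$ and $L_m$ are not Lagrangian isotopic.
\item[(3)] If $L$ is a torus and $n \neq m$, then $L_n$ and $L_m$ can be made disjoint by smooth isotopies, but not by Lagrangian isotopies.
\end{itemize}
\end{theorem}

\begin{remark}
The surfaces $L_n$ are related by symplectomorphisms, so no invariant of the triple $(X,\omega,L_n)$, such as the Maslov class or a count of holomorphic discs, can tell them apart.
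\end{remark}

Theorem \ref{thm:twist} bears on the following sharp form of the Lagrangian knot problem.

\medskip
\noindent{\bf Problem 1:} Let two Lagrangian surfaces of genus $g \ge 1$ be related by a symplectomorphism which is smoothly isotopic to the identity. Must they be Lagrangian isotopic?
\medskip

We are not aware of an earlier counterexample in any positive genus. The answer is negative for every $g$, in closed and in exact symplectic manifolds.

\begin{theorem}\label{thm:ex}
Let $g \ge 1$.
\begin{itemize}
\item[(i)] Let $X \subset \mathbb{CP}^N$ be a smooth $K3$ surface with the Fubini--Study form. Then $X$ contains Lagrangian surfaces $L$ of genus $g$ with $[L] \neq 0$. For every such $L$ and every $k$, there are spheres $S_1, \dots, S_k$ to which Theorem \ref{thm:twist} applies.
\item[(ii)] Let $L$ be a surface of genus $g$, let $S$ be a $2$-sphere and let $W$ be the Liouville completion of the plumbing of $T^*L$ and $T^*S$ at one point. The surfaces $\tau_S^{2n}(L) \subset W$, $n \in \mathbb{Z}$, are smoothly isotopic, but no two of them are Lagrangian isotopic.
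\end{itemize}
\end{theorem}

The condition $[L] \neq 0$ is automatic when $g \ge 2$. Our method gives no information about null-homologous tori. Nor does it address the question of Hind and Ivrii \cite{hi} on Lagrangian isotopy inside $T^*L$ itself.

Section \ref{sec:sw} defines $q_\delta$ and evaluates it on squared Dehn twists. Section \ref{sec:adj} contains the proof of Theorem \ref{thm:adj}. Theorems \ref{thm:twist} and \ref{thm:ex} are deduced in Section \ref{sec:noniso}.

\section{Seiberg-Witten invariants of symplectomorphisms}\label{sec:sw}

Fix a symplectic $K3$ surface $(X,\omega)$ and a class $\delta \in \Delta_\omega$, and write $\kappa = [\omega]$. In this section and the next, $g$ denotes a Riemannian metric and $R$ its scalar curvature.

Let $E$ be a Hermitian line bundle with $c_1(E) = \delta$, and let $\mathbb{S}^+$ be the positive spinor bundle of the spin structure. Let $\Pi$ be the contractible space of pairs $(g,\mu)$, where $\mu$ is a real $g$-self-dual $2$-form. The Seiberg-Witten equations with parameter $(g,\mu)$, for a unitary connection $a$ on $E$ and a section $\Phi$ of $\mathbb{S}^+ \otimes E$, are
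\begin{equation}\label{eq:sw}
D_a \Phi = 0, \qquad \rho(F_a^+ + i\mu) = (\Phi\Phi^*)_0.
\end{equation}
Here $\rho$ is Clifford multiplication. The Dirac operator has complex index $1$ and $b^+(X) = 3$, so the moduli space has virtual dimension $-2$.

For $x \in H^2(X;\mathbb{R})$, let $x^+$ be its projection to the space $H^+_g$ of self-dual harmonic forms. Put
\[
v(g,\mu) = (\text{harmonic part of } \mu) - 2\pi\delta^+ \in H^+_g.
\]
By Hodge theory there is a connection $a$ with
\begin{equation}\label{eq:hodge}
iF_a^+ = \mu - v(g,\mu),
\end{equation}
and \eqref{eq:sw} has a reducible solution exactly when $v(g,\mu) = 0$. Let $\Pi^* \subset \Pi$ be the set where $v \neq 0$, and let
\[
\mathcal{P} = \{ x \in H^2(X;\mathbb{R}) \mid x^2 > 0 \}.
\]
For any maximal positive definite subspace $H$, orthogonal projection $\mathcal{P} \to H \setminus \{0\}$ is a homotopy equivalence. It follows that $v : \Pi^* \to \mathcal{P} \simeq S^2$ is a homotopy equivalence too.

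Let $B$ be a compact oriented surface and $\Gamma : B \to \Pi^*$ a piecewise smooth map such that \eqref{eq:sw} has no solutions over $\partial B$. After a small perturbation of $\Gamma$, the parametrised moduli space is a finite set. An orientation of $H^+$, fixed once and for all, gives a signed count $\#\Gamma \in \mathbb{Z}$. This count is unchanged if $\Gamma$ is pulled back by a family of diffeomorphisms acting trivially on cohomology. For closed $B$ it depends only on the bordism class of $\Gamma$ in $\Pi^*$. By the families wall-crossing formula \cite{ll,bk}, it equals $\pm 1$ on a $2$-sphere linking the wall $\{v = 0\}$ once. With a suitable choice of generator of $H_2(\mathcal{P};\mathbb{Z})$ we therefore have
\begin{equation}\label{eq:wall}
\#\Gamma = \deg(v \circ \Gamma) \quad \text{whenever } B \text{ is closed}.
\end{equation}

Next we recall Taubes' form of the equations; see \cite{tau,ht}. Suppose that on an open set $U \subset X$ the metric $g$ is determined by a symplectic form $\theta$ and a compatible almost complex structure $J$, with Nijenhuis tensor $N_J$. Over $U$ we have $\mathbb{S}^+ = K^{1/2} \oplus K^{-1/2}$, where $\rho(\theta)$ acts on the summands by $-2i$ and $2i$. Projecting the spin connection gives a connection $b_0$ on $K^{1/2}$, and we define $\mu_\theta$ by $i\mu_\theta = F_{b_0}^+$. Replacing $(\theta,J)$ by $(-\theta,-J)$ changes the sign of $\mu_\theta$. If $J$ is integrable then the splitting is parallel and $\mu_\theta = R\theta/8$.

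Suppose that $\mu = \mu_\theta + r\theta/4$ on $U$, for a constant $r > 0$. Write $\Phi = (\alpha,\beta)$ and let $b = a \otimes b_0$ be the connection on $E \otimes K^{1/2}$. Then \eqref{eq:sw} becomes
\begin{equation}\label{eq:taubes}
\bar\partial_b \alpha + \bar\partial_b^* \beta = 0, \qquad F_b^{0,2} = \tfrac12 \bar\alpha \beta, \qquad i\Lambda F_b = \tfrac12 ( r - |\alpha|^2 + |\beta|^2 ),
\end{equation}
where $F \wedge \theta = (\Lambda F) \, dvol$. Put
\[
e = |\nabla_b \alpha|^2 + \tfrac12 (r - |\alpha|^2)^2 + \tfrac12 |\alpha|^2 |\beta|^2 + \tfrac{r}{2} |\beta|^2.
\]

\begin{lemma}\label{lem:taubes}
There is a universal constant $C_0$ such that, for every solution and every smooth $\psi \ge 0$ with compact support in $U$,
\[
\int \psi \, e \le r \int \psi \, (iF_a - \mu_\theta) \wedge \theta + C_0 \int \big( \psi |N_J| |\beta| + |d\psi| |\Phi| \big) |\nabla_b \alpha|.
\]
\end{lemma}
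\begin{proof}
Write $\approx$ for equality up to an error bounded by a universal multiple of the last integral. The form $\bar\partial_b^2 \alpha - F_b^{0,2}\alpha$ is a contraction of $N_J$ with $\nabla_b \alpha$. So the first two equations of \eqref{eq:taubes} and integration by parts give
\[
2\int \psi |\bar\partial_b \alpha|^2 = -2 \, \mathrm{Re} \int \langle \bar\partial_b ( \psi \, \bar\partial_b \alpha ), \beta \rangle \approx - \int \psi |\alpha|^2 |\beta|^2.
\]
Since $d\theta = 0$, we have $2\bar\partial_b^* \bar\partial_b \alpha = \nabla_b^* \nabla_b \alpha - i\Lambda F_b \, \alpha$. Hence
\[
\int \psi \big( |\nabla_b \alpha|^2 + |\alpha|^2|\beta|^2 - i\Lambda F_b |\alpha|^2 \big) \approx 0.
\]
Add $r \int \psi \, i\Lambda F_b = r \int \psi (iF_a - \mu_\theta) \wedge \theta$ to both sides. By the third equation of \eqref{eq:taubes}, the integrand on the left becomes $\psi e$.
\end{proof}

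Now let $\theta$ be a symplectic form on all of $X$ with $c_1(\theta) = 0$ and $\delta \cdot [\theta] \le 0$. A {\em Taubes parameter} for $\theta$ is a pair $(g, \mu_\theta + r\theta/4)$, where $g$ comes from a compatible $J$ and $r > C_0^2 \sup |N_J|^2$. The Taubes parameters for $\theta$ form a contractible space.

\begin{lemma}[Taubes]\label{lem:empty}
At a Taubes parameter for $\theta$, the equations \eqref{eq:sw} have no solutions. Moreover $[\theta] \in H^+_g$ and $v \cdot [\theta] > 0$.
\end{lemma}
\begin{proof}
As $c_1(\theta) = 0$, we have $\int \mu_\theta \wedge \theta = 0$. Lemma \ref{lem:taubes} with $\psi = 1$ gives
\[
\int e \le 2\pi r \, \delta \cdot [\theta] + \tfrac12 \int \big( |\nabla_b \alpha|^2 + r|\beta|^2 \big).
\]
This forces $|\alpha|^2 = r$ everywhere, which is impossible because $c_1(E \otimes K^{1/2}) = \delta \neq 0$. The form $\theta$ is closed and self-dual, so $[\theta] \in H_g^+$ and $v \cdot [\theta] = r[\theta]^2/4 - 2\pi \delta \cdot [\theta] > 0$.
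\end{proof}

Since $\delta \cdot \kappa = 0$, this applies to both $\omega$ and $-\omega$. Let $f$ be a symplectomorphism acting trivially on cohomology. A {\em strip} for $f$ is a piecewise smooth map $\Gamma : \mathbb{R} \times [-1,1] \to \Pi^*$ such that
\[
\Gamma(t+1,s) = f^*\Gamma(t,s), \qquad \Gamma(t,\pm 1) \text{ is a Taubes parameter for } \pm\omega.
\]
Equivalently, $\Gamma$ is a path of fibrewise parameters on the mapping torus
\[
X_f = [0,1] \times X / (1,x) \sim (0,f(x)).
\]
Strips exist because the wall has codimension $3$. A generic strip has no solutions over $\{0\} \times [-1,1]$, and we let $\#\Gamma$ be the count over $[0,1] \times [-1,1]$.

The map $v \circ \Gamma$ descends to the cylinder $\mathbb{R}/\mathbb{Z} \times [-1,1]$. By Lemma \ref{lem:empty}, the line segment from $v(\Gamma(t,\pm 1))$ to $\pm\kappa$ lies in $\mathcal{P}$. These segments cap off the two ends of the cylinder and give a map $S^2 \to \mathcal{P}$, whose degree we call $\deg \Gamma$. Define
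\[
q_\delta(f) = \#\Gamma - \deg\Gamma.
\]

\begin{lemma}\label{lem:inv}
The integer $q_\delta(f)$ does not depend on $\Gamma$, and $q_\delta(ff') = q_\delta(f) + q_\delta(f')$. It is constant along any smooth path of pairs $(\omega_\lambda, f_\lambda)$ with $f_\lambda^*\omega_\lambda = \omega_\lambda$ and $\delta \cdot [\omega_\lambda] = 0$.
\end{lemma}
\begin{proof}
Take such a path, with $0 \le \lambda \le 1$, and generic strips $\Gamma_0, \Gamma_1$ for its endpoints. Join them by maps $\Gamma_\lambda : \mathbb{R} \times [-1,1] \to \Pi$ which satisfy the periodicity and boundary conditions for $(\omega_\lambda,f_\lambda)$, but are allowed to meet the wall. We may assume that the two-dimensional face $\{t = 0\}$ misses the wall.

Apply \eqref{eq:wall} to the boundary of the cube $[0,1] \times [-1,1] \times [0,1]$ with coordinates $(t,s,\lambda)$. The faces $t = 0$ and $t = 1$ are related by $f_\lambda^*$, so their contributions to each side of \eqref{eq:wall} cancel. The faces $s = \pm 1$ carry no solutions. The segments to $\pm[\omega_\lambda]$ show that the images of these faces under $v$ are homologous to the differences of the caps. Therefore $\#\Gamma_1 - \#\Gamma_0 = \deg\Gamma_1 - \deg\Gamma_0$. This proves the last assertion, and a constant path gives the first.

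For additivity, choose strips $\Gamma, \Gamma'$ for $f, f'$ with $\Gamma'(0,\cdot) = \Gamma(1,\cdot)$. Placing their restrictions to $0 \le t \le 1$ side by side gives a strip for $ff'$. Both the counts and the degrees add.
\end{proof}

Let $S \subset X$ be a Lagrangian sphere. Then $[S] \in \Delta_\omega$, and $\tau_S$ acts on cohomology by the reflection $x \mapsto x + (x \cdot [S])[S]$. We need the following result of Seidel \cite[Section 1]{sei3}. Let $U$ be a Weinstein neighbourhood of $S$ and let $\eta$ be the pullback to $U$ of the round area form of $S$. For small $\lambda \ge 0$ there is a smooth family $f_\lambda$ of compactly supported symplectomorphisms of $(U,\omega + \lambda\eta)$ with $f_0 = \tau_S^2$. For $\lambda > 0$, the map $f_\lambda$ is isotopic to the identity through such symplectomorphisms. In particular $\tau_S^2$ is smoothly isotopic to the identity, by an isotopy supported in $U$.

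Smirnov \cite{smi} evaluated his invariant on loops of K\"ahler structures. The next theorem is the corresponding statement for an arbitrary Lagrangian sphere, and we prove it by a symmetry argument.

\begin{theorem}\label{thm:odd}
Let $S$ be a Lagrangian sphere in a symplectic $K3$ surface and let $\delta \in \Delta_\omega$. Then $q_\delta(\tau_S^2)$ is odd if $\delta = \pm[S]$, and zero otherwise.
\end{theorem}
\begin{proof}
Write $\tau = \tau_S$ and suppose first that $\delta = \pm[S]$, so that $\tau^*\delta = -\delta$. Define $\iota : \Pi \to \Pi$ by $\iota(g,\mu) = (\tau^*g, -\tau^*\mu)$. Pullback by $\tau$ replaces $E$ by its dual. Charge conjugation replaces it by its dual again and changes the sign of the perturbation. Their composite therefore identifies the equations \eqref{eq:sw} at $(g,\mu)$ with those at $\iota(g,\mu)$. We also have
\[
\iota^2 = (\tau^2)^*, \qquad v \circ \iota = -\tau^* \circ v,
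\]
and $\iota$ exchanges the Taubes parameters for $\omega$ and for $-\omega$.

We construct a strip for $\tau^2$ satisfying
\begin{equation}\label{eq:sym}
\Gamma(t + \tfrac12, -s) = \iota \, \Gamma(t,s).
\end{equation}
Choose $\Gamma$ generically on $\{0\} \times [-1,1]$. This determines it on $\{\frac12\} \times [-1,1]$. Extend it generically over $[0,\frac12] \times [-1,1]$, subject to the boundary conditions, and then use \eqref{eq:sym}. The solutions with $0 < t < \frac12$ are in bijection with those with $\frac12 < t < 1$, so $\#\Gamma$ is even.

The involution $(t,s) \mapsto (t+\frac12,-s)$ of the cylinder extends to the antipodal map of the capped cylinder $S^2$. Since $\tau^*\kappa = \kappa$, our map $S^2 \to \mathcal{P}$ intertwines the antipodal map with $-\tau^*$. Choose a maximal positive definite subspace $H \subset \delta^\perp$. Projection to $H$ intertwines $-\tau^*$ with $-1$. We obtain an odd map $S^2 \to H \setminus \{0\}$, which has odd degree by Borsuk's theorem. Thus $\deg\Gamma$ is odd, and so is $q_\delta(\tau^2)$.

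Now suppose that $\delta \neq \pm[S]$. Both classes have square $-2$, so they are linearly independent. After shrinking $U$, we can then extend $\eta$ to a closed form on $X$ with $\delta \cdot [\eta] = 0$. Lemma \ref{lem:inv}, applied to the path $(\omega + \lambda\eta, f_\lambda)$ followed by an isotopy to the identity, gives $q_\delta(\tau^2) = 0$.
\end{proof}

\section{The adjunction inequality}\label{sec:adj}

We begin with the metrics used to stretch a neighbourhood of the surface, and with their scalar curvature.

Let $L$ be a closed oriented surface with Euler characteristic $\chi(L) \le 0$. Give it a metric $g_L$, with area form $\sigma$ and scalar curvature $R_L$. Let $\nu \to L$ be a Hermitian line bundle of degree $-\chi(L)$. Choose a unitary connection whose angular $1$-form $\gamma$, defined off the zero section, satisfies
\[
d\gamma = -k\sigma, \qquad \text{where} \quad k \int_L \sigma = -2\pi\chi(L).
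\]
Thus $k$ is a non-negative constant. Let $x : \nu \to \mathbb{R}$ be half the squared norm, and let $N = \{ x \le x_0 \}$, where $x_0>0$ and $kx_0 \le \frac12$. Fix two smooth functions on $[0,x_0]$:
\begin{itemize}
\item a non-increasing function $h$, equal to $1$ on $[0,x_0/2]$ and to $0$ on $[2x_0/3,x_0]$;
\item a function $\varphi$, equal to $2x$ near $0$, positive for $x > 0$ and constant on $[x_0/3,x_0]$.
\end{itemize}
For $T \ge 0$ put $y = x - Th(x)$ and $w = 1 - ky$, so that $w \ge \frac12$. Define
\[
\omega_{N,T} = w\sigma + dy \wedge \gamma, \qquad g_{N,T} = w \, g_L + \varphi^{-1} dy^2 + \varphi \, \gamma^2.
\]
These extend smoothly over the zero section, and they do not depend on $T$ where $x \ge 2x_0/3$. Increasing $T$ inserts a long cylinder into each normal disc. We have
\[
\omega_{N,T} = \omega_{N,0} - T \, d(h\gamma),
\]
and $-d(h\gamma)$ extends to $2\pi$ times a Thom form of $N$.

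\begin{lemma}\label{lem:scal}
The metric $g_{N,T}$ is K\"ahler, with K\"ahler form $\omega_{N,T}$ and scalar curvature
\[
R = \frac{ R_L - \partial_y^2 (w\varphi) }{w}.
\]
The integral $\int_N R$ does not depend on $T$. There is a constant $C>0$ such that, for all $T$,
\[
|R| \le C, \qquad \int_N R^2 \le C(1+T), \qquad vol(N) \ge T/C.
\]
\end{lemma}
\begin{proof}
This is an instance of the Calabi ansatz; compare \cite{hs}. Let $\zeta$ be a local holomorphic coordinate on $L$. The forms of type $(1,0)$ are spanned by $d\zeta$ and $\varphi^{-1}dy + i\gamma$. Their wedge product is closed, so the almost complex structure is integrable and this product is a holomorphic volume form. The Ricci form is therefore $\frac12 R_L \sigma - i\partial\bar\partial \log(w\varphi)$. For a function $G(y)$ we have $2i\partial\bar\partial G = d(\varphi G' \gamma)$, and hence $2i\Lambda\partial\bar\partial G = (w\varphi G')'/w$. Taking $G = \log(w\varphi)$ gives the formula for $R$.

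The volume form is $w \, \sigma \wedge dy \wedge \gamma$ and $y$ ranges over $[-T,x_0]$. This gives the bound on the volume. At $y = -T$ we have $\partial_y(w\varphi) = 2(1+kT)$, while at $y = x_0$ this derivative does not depend on $T$. So $\int_N R$ is an affine function of $T$, and by Gauss--Bonnet its slope is
\[
2\pi \Big( 4\pi\chi(L) + 2k \int_L \sigma \Big) = 0.
\]

On $\{x \ge x_0/2\}$ the function $w\varphi$ is affine in $y$, so $R = R_L/w$. Here $R$ is bounded and $\int R^2 \le C\int dy/w \le C(1+T)$. On $\{x \le x_0/2\}$ we have $\partial_y = \partial_x$, so $R = (R_L + 2k\varphi')/w - \varphi''$. This is bounded, and the region has volume at most $C(1+T)$.
\end{proof}

Fix $r > 0$ and a class $\ell \in H_2(X;\mathbb{Z})$ with $\delta \cdot \ell < 0$. Consider the following data on $X$:
\begin{itemize}
\item finitely many disc bundles $N_j$ as above, disjointly embedded in $X$ with their given orientations, whose zero sections represent $\ell$;
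\item weights $\lambda_j \ge 0$ with $\sum_j \lambda_j = 1$;
\item a parameter $(g,\mu) \in \Pi$ and a closed $2$-form $\theta$ such that, on each $N_j$,
\begin{equation}\label{eq:model}
g = g_{N_j,0}, \qquad \theta = \omega_{N_j,0}, \qquad \mu = (R/8 + r/4)\theta.
\end{equation}
\end{itemize}
Outside the $N_j$ we assume no relation between $g$, $\mu$ and $\theta$, and $\theta$ may be degenerate. Define $(g_T,\mu_T,\theta_T)$ by leaving the data unchanged outside the $N_j$, and by using $g_{N_j,\lambda_j T}$ and $\omega_{N_j,\lambda_j T}$ in \eqref{eq:model}. Then
\begin{equation}\label{eq:class}
[\theta_T] = [\theta] + 2\pi T \ell.
\end{equation}

\begin{lemma}\label{lem:stretch}
The following hold for all sufficiently large $T$, uniformly over compact families of such data.
\begin{itemize}
\item[(a)] The equations \eqref{eq:sw} have no solutions with parameter $(g_T,\mu_T)$.
\item[(b)] We have $[\theta_T] \in \mathcal{P}$, and $v(g_T,\mu_T)$ is not a negative multiple of $[\theta_T]^+$.
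\end{itemize}
\end{lemma}
\begin{proof}
We take $T \ge 1$ and write $\|\cdot\|$ for the $L^2$-norm of $g_T$. The letter $C$ denotes constants which are independent of $T$ and of the solution, and uniform over compact families of data. By Lemma \ref{lem:scal}, both $R$ and $\mu_T$ are bounded pointwise by $C$. For every connection $a$ on $E$, the identity $\delta^2 = -2$ gives
\begin{equation}\label{eq:cw}
\|F_a^-\|^2 = \|F_a^+\|^2 + 8\pi^2.
\end{equation}

(a) Choose $\psi : X \to [0,1]$, supported in the interior of $\bigcup_j N_j$ and equal to $1$ on the part $x \le 3x_0/4$ of each $N_j$. The data do not depend on $T$ on a neighbourhood of the support of $1 - \psi$.

Suppose that $(a,\Phi)$ is a solution, possibly reducible. The Weitzenb\"ock formula gives
\[
\tfrac12 d^*d |\Phi|^2 + |\nabla_a \Phi|^2 + \tfrac12 |\Phi|^4 \le C|\Phi|^2.
\]
By the maximum principle, $|\Phi| \le C$. Now multiply the inequality by a fixed cut-off function, equal to $1$ on the support of $d\psi$ and supported where $g_T = g$, and integrate. This bounds the $L^2$-norm of $\nabla_a\Phi$ on the support of $d\psi$.

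On each $N_j$ the structure is K\"ahler, so $N_J = 0$ and $|\nabla_b\alpha| \le |\nabla_a\Phi|$. Also $\int \psi \, \mu_{\theta_T} \wedge \theta_T = \frac14 \int \psi R$ is independent of $T$, by Lemma \ref{lem:scal}. Put $\mathcal{E} = \int \psi \, e \ge 0$. Lemma \ref{lem:taubes} gives
\[
\mathcal{E} \le r\int \psi \, iF_a \wedge \theta_T + C = 2\pi r \, \delta \cdot [\theta_T] - r\int (1-\psi) \, iF_a \wedge \theta + C.
\]
Using \eqref{eq:class} and $\delta \cdot \ell \le -1$, we obtain
\begin{equation}\label{eq:energy}
\mathcal{E} \le -4\pi^2 r T + C\|F_a\| + C.
\end{equation}

It remains to bound $\|F_a\|$. Where $\psi = 1$ we have $F_a^+ = F_b^+ - iR\theta_T/8$. There $|F_b^+|^2 \le Ce$, by \eqref{eq:taubes} and the bound on $|\beta|$. The rest of $X$ has bounded volume, and $|F_a^+| \le C$ there by \eqref{eq:sw}. Lemma \ref{lem:scal} and \eqref{eq:cw} now give $\|F_a\|^2 \le C(\mathcal{E} + T)$. Substituting in \eqref{eq:energy},
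\[
\mathcal{E} + 4\pi^2 r T \le C\sqrt{\mathcal{E} + T}.
\]
This is impossible for large $T$.

(b) Let $V$ be the volume of $(X,g_T)$, which tends to infinity with $T$. On the $N_j$ the form $\theta_T$ is the K\"ahler form. So Lemma \ref{lem:scal} gives
\[
[\theta_T]^2 \ge 2V - C, \quad \int \mu_T \wedge \theta_T \ge \frac{rV}{2} - C, \quad \|\mu_T\| \le C\sqrt{V}, \quad \|\theta_T^-\| \le C.
\]
In particular $[\theta_T] \in \mathcal{P}$ for large $T$. Let $p$ be the harmonic form representing $[\theta_T]^+$. Then $\int p \wedge \theta_T = \|p\|^2 \ge [\theta_T]^2$, so $\|p\| \to \infty$.

Suppose that $v(g_T,\mu_T) = -mp$ with $m > 0$. By \eqref{eq:hodge} there is a connection with $iF_a^+ = \mu_T + mp$. Using \eqref{eq:cw} we find
\begin{align*}
2\pi \, \delta \cdot [\theta_T] = \int iF_a \wedge \theta_T &\ge \int \mu_T \wedge \theta_T + m\|p\|^2 - \|F_a^-\| \, \|\theta_T^-\| \\
&\ge \frac{rV}{2} - C\sqrt{V} - C + m\|p\| \big( \|p\| - C \big).
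\end{align*}
For large $T$ the right side is positive, whatever the value of $m$. The left side is negative by \eqref{eq:class}, which is a contradiction.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:adj}}]
Let $\delta \in \Delta_\omega$ satisfy $\delta \cdot [L] \neq 0$. We must show that $q_\delta(f) = 0$. Orient $L$ so that $\ell = [L]$ has $\delta \cdot \ell < 0$. We will construct a strip which has no solutions and has degree zero.

All choices below are made fibrewise on the mapping torus $X_f \to \mathbb{R}/\mathbb{Z}$. Each fibre carries the form $\omega$, and the cohomology groups of the fibres are canonically identified.

\medskip
{\em Step 1: the family of surfaces.} Let $L_u$, $0 \le u \le 1$, be a Lagrangian isotopy with $L_0 = f(L)$, such that $L_1$ is equal to $L$ or disjoint from it. We take it to be constant near its ends, and we regard $L_u$ as lying in the fibre of $X_f$ over $u$. Every $L_u$ represents $\ell$.

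If $L_1 = L$, the orientations agree because $\ell \neq 0$. The $L_u$ then form a bundle of oriented surfaces over $P = \mathbb{R}/\mathbb{Z}$, and we put $\lambda(u) = 1$.

If $L_1 \cap L = \emptyset$, extend the family constantly to a slightly larger closed interval $P$ containing $[0,1]$ in its interior. Distinct members of the family which lie in the same fibre of $X_f$ are then disjoint. Choose a smooth function $\lambda : P \to [0,1]$, vanishing near $\partial P$, whose values at the points of $P$ over any $t \in \mathbb{R}/\mathbb{Z}$ sum to $1$.

\medskip
{\em Step 2: making the surfaces symplectic in two ways.} Since $\ell \neq 0$ and $\ell^2 \ge 0 > \delta^2$, the classes $\ell$ and $\delta$ are linearly independent. Choose $\xi \in H^2(X;\mathbb{R})$ with $\xi \cdot \ell = 1$ and $\xi \cdot \delta = 0$. Choose a smooth family of area forms $\sigma_u$ on $L_u$, of total area $1$.

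There is a smooth family of closed forms $\eta_t$ in the class $\xi$ which restrict to $\sigma_u$ on $L_u$ whenever $u$ lies over $t$. Locally in $t$, it is obtained by correcting any representative of $\xi$ by an exact form. The conditions are convex, so a partition of unity on the circle gives a global family.

Fix $\epsilon > 0$ so small that $\pm\omega + \epsilon'\eta_t$ is symplectic for all $t$ and all $\epsilon' \in [0,\epsilon]$. Put
\[
\omega_t^{\pm} = \pm\omega + \epsilon\eta_t.
\]
Because $L_u$ is Lagrangian, both $\omega_t^+$ and $\omega_t^-$ restrict to $\epsilon\sigma_u$ on it.

\medskip
{\em Step 3: a common model.} The oriented normal bundle $\nu_u$ of $L_u$ has degree $-\chi(L)$. Choose, smoothly in $u$, a metric on $L_u$ with area form $\epsilon\sigma_u$, a Hermitian structure on $\nu_u$ and a connection with constant curvature. These define model disc bundles $N_u \subset \nu_u$.

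The $\omega_t^\pm$-orthogonal complement of $TL_u$ projects isomorphically onto $\nu_u$. This projection preserves orientation for both signs, since $\omega_t^+$ and $\omega_t^-$ induce the same orientations of $X$ and of $L_u$. So, for small $x_0$, the symplectic neighbourhood theorem with parameters gives embeddings $j_u^{\pm 1} : N_u \to X$ with
\[
(j_u^{\pm 1})^*\omega_t^\pm = \omega_{N_u,0}.
\]
They are the identity on $L_u$ and induce on $\nu_u$ multiplication by a positive function. By uniqueness of tubular neighbourhoods, after decreasing $x_0$ we can join them by a smooth family of embeddings $j_u^s$, $-1 \le s \le 1$, equal to the identity on $L_u$. We may assume that, for each $s$, the images of distinct $N_u$ in one fibre are disjoint.

For $(t,s) \in \mathbb{R}/\mathbb{Z} \times [-1,1]$ choose a metric $g_{t,s}$ and a closed form $\theta_{t,s}$ on the fibre over $t$, with the following properties:
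\begin{itemize}
\item they agree with the model on $j_u^s(N_u)$, for each $u$ over $t$;
\item $[\theta_{t,s}] = s\kappa + \epsilon\xi$;
\item $\theta_{t,\pm 1} = \omega_t^\pm$, and $g_{t,\pm 1}$ comes from an almost complex structure $J_t^\pm$ compatible with $\omega_t^\pm$.
\end{itemize}
The forms $\theta_{t,s}$ exist by the argument of Step 2, because $(s\kappa + \epsilon\xi) \cdot \ell = \epsilon$ is the area of the zero section in the model.

Fix $r > C_0^2 \sup_{t,\pm} |N_{J_t^\pm}|^2$. Choose self-dual forms $\mu_{t,s}$ which satisfy \eqref{eq:model} on each $j_u^s(N_u)$, and which equal $\mu_{\omega_t^\pm} + r\omega_t^\pm/4$ when $s = \pm 1$. These two requirements are consistent because the model is K\"ahler.

\medskip
{\em Step 4: stretching.} With the weights $\lambda(u)$, we now have a compact family of data as in Lemma \ref{lem:stretch}. Denote the stretched parameters by $\Gamma_T(t,s) \in \Pi$. They depend smoothly on $t$, since $\lambda$ vanishes near $\partial P$. By \eqref{eq:class} the stretched closed form has class
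\[
s\kappa + \epsilon\xi + 2\pi T\ell,
\]
which does not depend on $t$. Fix $T_1$ such that Lemma \ref{lem:stretch} applies to $\Gamma_{T_1}(t,s)$ for all $(t,s)$.

For $s = \pm 1$ and any $T \ge 0$, the stretched form is symplectic on all of $X$ and compatible with the stretched metric. It is a deformation of $\pm\omega$, so it has $c_1 = 0$. Its pairing with $\delta$ is $2\pi T \, \delta \cdot \ell \le 0$. The Nijenhuis tensor vanishes on the disc bundles and is unchanged elsewhere. Hence $\Gamma_T(t,\pm 1)$ is a Taubes parameter for this form.

Let $\Gamma$ be the concatenation of the following five paths of fibrewise parameters:
\begin{itemize}
\item[(1)] Taubes parameters for $-\omega + \epsilon'\eta_t$, with $\epsilon'$ increasing from $0$ to $\epsilon$, ending at $\Gamma_0(t,-1)$;
\item[(2)] $\Gamma_T(t,-1)$, with $T$ increasing from $0$ to $T_1$;
\item[(3)] $\Gamma_{T_1}(t,s)$, with $s$ increasing from $-1$ to $1$;
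\item[(4)] $\Gamma_T(t,1)$, with $T$ decreasing from $T_1$ to $0$;
\item[(5)] Taubes parameters for $\omega + \epsilon'\eta_t$, with $\epsilon'$ decreasing from $\epsilon$ to $0$, starting at $\Gamma_0(t,1)$.
\end{itemize}
There are no solutions over (3), by Lemma \ref{lem:stretch}(a). There are none over the other four paths, by Lemma \ref{lem:empty}. After reparametrising by $s \in [-1,1]$, we have a strip for $f$ with $\#\Gamma = 0$.

\medskip
{\em Step 5: the degree.} The cohomology classes of the closed forms used in (1)--(5) form a path $c(s)$ in $\mathcal{P}$ from $-\kappa$ to $\kappa$, which does not depend on $t$. By Lemmas \ref{lem:empty} and \ref{lem:stretch}(b), the non-zero vector $v(\Gamma(t,s))$ is never a negative multiple of $c(s)^+$, where the projection is taken for the metric of $\Gamma(t,s)$.

We can therefore deform $v(\Gamma(t,s))$ linearly to $c(s)^+$, and then deform $c(s)^+$ linearly to $c(s)$, without leaving $\mathcal{P}$. At $s = \pm 1$ the first deformation runs along the capping segments and the second is constant. So the map $S^2 \to \mathcal{P}$ which defines $\deg\Gamma$ is homotopic to a map that factors through an interval. Thus $\deg\Gamma = 0$, and $q_\delta(f) = 0$.
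\end{proof}

\section{Non-isotopic Lagrangian surfaces}\label{sec:noniso}

\begin{proof}[{\bf Proof of Theorem \ref{thm:twist}}]
Write $f_n = \tau_{S_1}^{2n_1} \cdots \tau_{S_k}^{2n_k}$. Each $f_n$ is smoothly isotopic to the identity, which proves (1).

Suppose that $n_i \neq m_i$ and put $f = f_n f_m^{-1}$, so that $f(L_m) = L_n$. By Lemma \ref{lem:inv} and Theorem \ref{thm:odd},
\[
q_{[S_i]}(f) = (n_i - m_i) \, q_{[S_i]}(\tau_{S_i}^2) \neq 0.
\]
So $2[S_i]$ is $(f,\omega)$-basic, and it pairs non-trivially with $[L_m] = [L]$. Theorem \ref{thm:adj} gives (2).

A Lagrangian torus has trivial normal bundle, so the first assertion of (3) follows from (1). Suppose that $L_m$ and $L_n$ were Lagrangian isotopic to disjoint surfaces $L'$ and $L''$. Then $f(L')$ would be Lagrangian isotopic to $f(L_m) = L_n$, and hence to $L''$. This contradicts Theorem \ref{thm:adj} applied to $L'$.
\end{proof}

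\begin{proof}[{\bf Proof of Theorem \ref{thm:ex}}]
(i) The Lagrangian surfaces come from the standard hyperk\"ahler rotation; see \cite{huy} for the facts about $K3$ surfaces used here. Normalise $\omega$ so that $\kappa$ is a primitive integral class. The lattice of integral classes orthogonal to $\kappa$ has signature $(2,19)$ and contains a hyperbolic plane. So it contains a primitive class $\ell$ with $\ell^2 = 2g-2$.

Choose a generic real class $\kappa'$ orthogonal to $\kappa$ and $\ell$, with $(\kappa')^2 = \kappa^2$. The integral classes orthogonal to both $\kappa$ and $\kappa'$ are then the multiples of $\ell$, and none of them has square $-2$. By surjectivity of the period map and Yau's theorem, there is a marked hyperk\"ahler $K3$ surface whose K\"ahler forms $\omega_1,\omega_2,\omega_3$ satisfy $[\omega_1] = \kappa$ and $[\omega_2] = \kappa'$.

The complex structure with holomorphic $2$-form $\omega_1 + i\omega_2$ has Picard lattice $\mathbb{Z}\ell$. One of the classes $\pm\ell$ is therefore represented by a smooth connected curve of genus $g$, and this curve is Lagrangian for $\omega_1$. The moduli space of primitively polarised $K3$ surfaces of degree $\kappa^2$ is connected, so by Moser's theorem $\omega_1$ is symplectomorphic to $\omega$. This proves existence.

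Now let $L$ be any Lagrangian surface with $[L] \neq 0$. Then $[L]$ lies in the real subspace $\kappa^\perp$. Let $\mathcal{V}$ be the set of classes, with both signs, of the vanishing cycles of nodal degenerations of $X$ as a polarised $K3$ surface. These classes are represented by Lagrangian spheres \cite{sei3}. We claim that infinitely many of them pair non-trivially with $[L]$.

For this we use the description of nodal degenerations by periods. The period domain of $K3$ surfaces polarised by $\kappa$ is cut by a locally finite family of hyperplanes $\delta^\perp$, $\delta \in \Delta_\omega$. By the Torelli theorem, the complement of these hyperplanes parametrises marked $K3$ surfaces on which $\kappa$ is ample. A generic point of $\delta^\perp$ corresponds to a surface with one node and vanishing class $\pm\delta$. Each component of the period domain meets every such hyperplane, and remains connected when they are removed. Hence $\mathcal{V} = \Delta_\omega$.

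The integral lattice in $\kappa^\perp$ has the form $U \oplus M$, where $M$ is an even lattice of positive rank and $U$ has a basis $e_1,e_2$ with $e_1^2 = e_2^2 = 0$ and $e_1 \cdot e_2 = 1$. For $z \in M$ put
\[
\delta_z = e_1 - (1 + z^2/2) \, e_2 + z.
\]
These are elements of $\Delta_\omega$, distinct up to sign. Writing $[L] = a_1 e_1 + a_2 e_2 + z_0$ with $z_0 \in M$, we have
\[
\delta_z \cdot [L] = a_2 - a_1 + z \cdot z_0 - a_1 z^2/2.
\]
As $M$ is non-degenerate, this polynomial in $z$ vanishes identically only if $a_1 = a_2 = 0$ and $z_0 = 0$. Since $[L] \neq 0$, it is non-zero for infinitely many $z \in M$. This proves the claim, and with it (i).

\medskip
(ii) Let $X$ be an elliptic $K3$ surface with a section $Z$ and a reducible fibre, for instance the Kummer surface of a product of elliptic curves. Let $\Omega$ be a non-zero holomorphic $2$-form and put $\omega = \mathrm{Re}\,\Omega$. The symplectic forms $\mathrm{Re}(e^{it}\Omega)$ join $\omega$ to $-\omega$, so $c_1(\omega) = 0$. Every smooth complex curve in $X$ is Lagrangian for $\omega$.

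Let $S$ be the component of the reducible fibre which meets $Z$. It is a sphere, and it meets $Z$ transversely in one point. Take $g$ smooth fibres and perform Lagrangian surgery \cite{pol} at their points of intersection with $Z$. The result is a Lagrangian surface $L$, diffeomorphic to a connected sum of $g$ tori, which meets $S$ transversely in one point.

By the Weinstein neighbourhood theorem for transverse Lagrangians, a small Liouville subdomain $W_0 \subset W$ around $L \cup S$ embeds symplectically onto a neighbourhood of $L \cup S$ in $X$. We take $\tau_S$, and the smooth isotopy from $\tau_S^2$ to the identity, to be supported in $W_0$. Thus the surfaces $\tau_S^{2n}(L)$ are smoothly isotopic in $W$.

Suppose that two of them were Lagrangian isotopic in $W$. The negative Liouville flow takes Lagrangians to Lagrangians, maps $W_0$ into itself and eventually carries any compact set into $W_0$. So we can flow the first surface inwards, follow the image of the isotopy under the flow, and flow back out to the second surface. This gives a Lagrangian isotopy inside $W_0 \subset X$, contradicting Theorem \ref{thm:twist}.
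\end{proof}

\end{document}
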